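\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}{Problem}
\newcommand{\sff}{\mathrm{I\!I}}
\newcommand{\tM}{\tilde M}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}

\begin{document}
\title[Rigidity of analytic Lorentzian manifolds]{Rigidity of Analytic Lorentzian Manifolds with Cut Points, Conjugate Points and Trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen the rigidity theorems of Yi and Zhang for real-analytic Lorentzian manifolds. (i) In a globally hyperbolic spacetime, the time separation function on a thin layer around a compact set determines that set, with no assumption on cut points. (ii) If the boundary is timelike and null geodesics are non-trapping, the scattering relation near the light cone determines the manifold, with no assumption on conjugate points. (iii) In the globally hyperbolic case we allow trapping: the scattering relation determines the domain of outer communication, provided that in each of its components one null geodesic tangent to the boundary escapes. We also allow trapping in the boundary rigidity problem. As a consequence, compact analytic Riemannian manifolds with strictly convex boundary are determined, within that class, by their scattering relation. This removes the assumptions of hyperbolic trapping and no conjugate points from a theorem of Guedes Bonthonneau, Guillarmou and J\'ez\'equel.
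\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a connected Lorentzian manifold of signature $(-,+,\dots,+)$, possibly with timelike boundary. We ask how much of $(M,g)$ can be seen from outside when the manifold and the metric are real-analytic. Yi and Zhang \cite{YZ} proved global uniqueness under restrictions on cut points, conjugate points and trapped null geodesics. We show that most of these restrictions can be removed.

A \emph{spacetime} is a connected time-oriented Lorentzian manifold. Its \emph{time separation} $d(x,y)$ is the supremum of the lengths of future causal curves from $x$ to $y$, and is zero if there are none.

\begin{problem}[Time separation rigidity]
Suppose a map between the boundaries of two spacetimes, or between the exteriors of two compact sets, preserves time separation. Does it extend to an isometry?
\end{problem}

For the second problem, regard a manifold $M$ with timelike boundary as a closed domain in an analytic Lorentzian manifold $\tM$ without boundary. Write $\gamma_\xi$ for the geodesic of $\tM$ with initial velocity $\xi\in TM$. We say that $\xi$ \emph{escapes} if $\gamma_\xi(s)\in\tM\setminus M$ for some $s>0$, and that $M$ is \emph{non-trapping} if every null vector escapes.

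Let $\xi\in\partial TM:=TM|_{\partial M}$. If $\xi$ points strictly inward and $\gamma_\xi$ returns to $\partial M$, the \emph{interior scattering relation} $S^{in}(\xi)$ is the velocity at the first return. If $\xi$ is inward or tangent and escapes, the \emph{complete scattering relation} $S(\xi)$ is the velocity at the time
\[
\tau(\xi)=\sup\{s\ge0:\gamma_\xi([0,s])\subset M\}.
\]
An isometry $\varphi_0:\partial M_1\to\partial M_2$ identifies $\partial TM_1$ with $\partial TM_2$, the inward unit normals being paired. We say that the interior (or complete) scattering relations \emph{agree near the light cone} if they have the same domain and the same values on the causal vectors in some neighborhood of the null vectors.

\begin{problem}[Scattering rigidity]
If the scattering relations agree near the light cone, does $\varphi_0$ extend to an isometry?
\end{problem}

With $\nu$ the outward unit normal, put $\sff(v,v)=g(\nabla_v\nu,v)$. A vector $v\in T\partial M$ is \emph{strictly convex} if $\sff(v,v)>0$. The boundary is \emph{strictly null-convex} if all its null tangent vectors are strictly convex. A \emph{chord} is a nonconstant geodesic segment in $M$ that meets $\partial M$ exactly at its two ends.

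\subsection{Main results}
We begin with exterior measurements.

\begin{thm}\label{thm:ext}
Let $(N_1,g_1)$ and $(N_2,g_2)$ be analytic globally hyperbolic spacetimes without boundary, of the same dimension $n\ge2$. Let $U\subset N_1$ be open, let $K\subset U$ be compact, and let $\varphi_0:U\setminus K\to N_2$ be a smooth map with
\[
d_2(\varphi_0(x),\varphi_0(y))=d_1(x,y),\qquad x,y\in U\setminus K.
\]
Then $\varphi_0$ extends uniquely to an analytic isometry $\varphi$ from $U$ onto an open subset of $N_2$, and $\varphi$ preserves time separation.

If moreover $\varphi_0(U\setminus K)=U'\setminus K'$, where $K'$ is a compact subset of an open set $U'$, and $\varphi_0$ extends continuously to a bijection $\partial K\to\partial K'$, then $\varphi(U)=U'$.
\end{thm}

This contains \cite[Theorem 1.1]{YZ}, which assumes that $n\geq3$ and that null geodesics in $K$ and $K'$ have no cut points. In the first assertion the set $K'$ need not be given in advance. The proof in \cite{YZ} recovers the travel times of null geodesics, and this is where cut points must be excluded. We instead continue $\varphi_0$ across the level sets of a time function, using only maximizing timelike geodesics.

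Next we consider spacetimes with timelike boundary. Once trapping is allowed, part of $M$ may be hidden behind a horizon. The natural object to recover is the \emph{domain of outer communication}
\[
D(M)=I^+(\partial M)\cap I^-(\partial M).
\]
It is an open set containing $\partial M$, and it equals $M$ if $M$ is non-trapping. Call a null chord \emph{cut-free} if it is the only causal curve in $M$ between its ends, up to parametrization, and no two of its points are conjugate.

\begin{thm}\label{thm:bdry}
Let $(M_j,g_j)$, $j=1,2$, be analytic globally hyperbolic spacetimes of dimension $n\ge3$ with timelike boundary. Let $\varphi_0:\partial M_1\to\partial M_2$ be an analytic diffeomorphism preserving time separation. Suppose each component of $\partial M_1$ has a causal tangent vector $v$ such that $v$ and $(\varphi_0)_*v$ are strictly convex. Assume one of the following:
\begin{enumerate}
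\item[(a)] all null chords of $M_1$ and $M_2$ are cut-free;
\item[(b)] $M_1$ and $M_2$ are non-trapping, with strictly null-convex boundaries.
\end{enumerate}
Then $\varphi_0$ extends to an analytic isometry $D(M_1)\to D(M_2)$.
\end{thm}

Case (a) contains \cite[Theorem 1.2]{YZ}, whose hypotheses make null chords cut-free by \cite[Lemmas 4.1 and 4.2]{YZ}. It requires neither non-trapping nor any property of an extension. Case (b) allows cut points. In contrast with Theorem \ref{thm:ext}, some hypothesis like (a) or (b) is necessary, see Example \ref{ex:funnel}.

We now turn to the scattering relation. The first result assumes no causality condition.

\begin{thm}\label{thm:nt}
Let $(M_j,g_j)$, $j=1,2$, be analytic non-trapping Lorentzian manifolds of dimension $n\ge3$ with timelike boundary, and let $\varphi_0:\partial M_1\to\partial M_2$ be an isometry. If the interior or the complete scattering relations agree near the light cone, then $\varphi_0$ extends to an analytic isometry $M_1\to M_2$.
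\end{thm}

Theorems 1.3 and 1.4 of \cite{YZ} require in addition that each boundary component have a tangent geodesic whose initial point is not conjugate to any boundary point on it. Our second scattering result allows trapping.

\begin{thm}\label{thm:gh}
Let $(M_j,g_j)$, $j=1,2$, be analytic globally hyperbolic spacetimes of dimension $n\ge3$ with timelike boundary, and let $\varphi_0:\partial M_1\to\partial M_2$ be an isometry. Suppose each component of $D(M_1)$ contains the base point of an escaping null vector tangent to $\partial M_1$. If the interior or the complete scattering relations agree near the light cone, then $\varphi_0$ extends to an analytic isometry $D(M_1)\to D(M_2)$.
\end{thm}

A strictly convex null vector escapes immediately. Thus the theorem applies to the region $\{r\le r_0\}$ of the Kruskal spacetime of mass $m$, with $r_0>3m$, which contains both photon spheres and horizons. The escape hypothesis cannot be dropped, and $D(M_j)$ cannot be replaced by $M_j$, see Examples \ref{ex:zoll} and \ref{ex:hole}.

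Finally, product spacetimes give a Riemannian result. Here \emph{lens data} means the scattering relation on unit vectors together with the corresponding travel times.

\begin{thm}\label{thm:riem}
Let $(X_j,g_j)$, $j=1,2$, be compact connected analytic Riemannian manifolds of dimension at least $2$ with nonempty boundary, and let $\varphi_0:\partial X_1\to\partial X_2$ be an isometry. Assume one of the following:
\begin{enumerate}
\item[(a)] the interior or the complete lens data agree, and at least one vector tangent to $\partial X_1$ escapes;
\item[(b)] the scattering relations agree, and both boundaries are strictly convex.
\end{enumerate}
Then $\varphi_0$ extends to an analytic isometry $X_1\to X_2$.
\end{thm}

\subsection{Previous literature}
Riemannian boundary rigidity was posed by Michel \cite{Mic}. For smooth metrics, see \cite{PU} for simple surfaces and \cite{SUV} for manifolds with convex foliations. The two results closest to Theorem \ref{thm:riem} concern analytic metrics. Vargo \cite{Var} proved lens rigidity for non-trapping manifolds, under a non-conjugacy condition on each boundary component. Guedes Bonthonneau, Guillarmou and J\'ez\'equel \cite{GGJ} proved scattering rigidity for manifolds with strictly convex boundary, hyperbolic trapped set and no conjugate points, by analytic microlocal methods. Parts (a) and (b) contain these two theorems, respectively.

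In Lorentzian geometry the closest work is \cite{YZ}. Earlier, Lassas, Oksanen and Yang \cite{LOY} recovered the universal cover of an analytic spacetime from local time separation data, under a completeness assumption. Stefanov \cite{Ste} proved local conformal rigidity from the null scattering relation near a strictly convex direction. Oksanen and Sarkkinen \cite{OS} used regions that cannot communicate with the boundary to give smooth counterexamples to the Lorentzian Calder\'on problem.

The boundary jet was determined in \cite{LSU} for convex boundaries, and in \cite{SU} under the non-conjugacy condition. Zhou \cite{Zho} showed that lens data do not always determine it. Lemma \ref{lm:world} is a version of the argument of \cite{LSU}. To reach it at a concave point we use the involution attached to a glancing ray, which is familiar from Melrose's work \cite{Mel}.

Analytic continuation of isometries goes back to Myers \cite{Mye}, and was applied to inverse problems in \cite{LU}. The construction of the isometry along geodesics in Section \ref{sec:nt} follows \cite{Var,YZ}. The sweep in Section \ref{sec:ext} resembles proofs of the Hartogs extension theorem such as \cite{MP}. The use of a fastest causal curve in Section \ref{sec:gh} is borrowed from proofs of topological censorship, see \cite{CGS}.

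\subsection{Outline}
Section \ref{sec:pre} collects preliminaries, and Section \ref{sec:ext} proves Theorem \ref{thm:ext}. Section \ref{sec:info} extracts what we need from either scattering relation, and Section \ref{sec:jet} determines the metric near the boundary. Theorems \ref{thm:nt}--\ref{thm:riem} are proved in Section \ref{sec:scat}, and Theorem \ref{thm:bdry} in Section \ref{sec:bdry}. The appendices contain a deformation lemma and the examples.

\section{Preliminaries}\label{sec:pre}

\subsection{Lorentzian geometry}\label{sec:lor}
We use the standard notation $\ll$, $\le$, $I^\pm$, $J^\pm$. Causal curves are Lipschitz, with future (or past) causal derivative almost everywhere. All proofs apply equally if $d$ is defined with piecewise smooth curves. A spacetime, with or without timelike boundary, is \emph{globally hyperbolic} if it is causal and all sets $J^+(x)\cap J^-(y)$ are compact. A smooth function is \emph{temporal} if its differential is positive on future causal vectors. We fix auxiliary Riemannian metrics to measure norms and auxiliary lengths.

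We use the following facts. For the first two see \cite[Chapters 5 and 14]{One}, \cite{Min} and \cite{BS}. For the third see \cite[Propositions 2.4 and 2.6, Corollary 5.8]{AFS}.

\begin{enumerate}
\item[(L1)] A geodesic that converges to a point extends past it. If a future causal curve runs from $x$ to $y$ in a normal neighborhood of $x$, then the radial geodesic from $x$ to $y$ is future causal and at least as long. It is timelike unless the curve is a null pregeodesic.
\item[(L2)] A globally hyperbolic spacetime $N$ without boundary is strongly causal, and $\le$ is closed. It splits as $\R\times N_0$, where the first coordinate $t$ is temporal and tends to $\pm\infty$ along inextendible causal curves. The sets $J^\pm(C)\cap\{\pm t\le c\}$ are compact for compact $C$. Points $x\ll y$ are joined by a timelike geodesic of length $d(x,y)$, and every causal curve of this length between them is a pregeodesic.
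\item[(L3)] In a spacetime $M$ with timelike boundary, $\ll$ is open, and $x\le y\ll z$ or $x\ll y\le z$ implies $x\ll z$. There is a future timelike vector field tangent to $\partial M$. If $M$ is globally hyperbolic, it is isometric to the closure of an open subset of a smooth globally hyperbolic spacetime $N$ without boundary.
\end{enumerate}

In the last situation we restrict $t$ from $N$ to $M$. Causal curves in $M$ with ends in a compact set then stay in a compact set. There $dt(v)$ is comparable to $|v|$ for future causal $v$, so these curves have bounded auxiliary length. Parametrize them on $[0,1]$ so that $t$ is affine. By the Arzel\`a--Ascoli theorem, any sequence of them has a uniformly convergent subsequence, and the limit is causal or constant. We call it a \emph{limit curve}.

\subsection{Boundary normal coordinates}\label{sec:normal}
Let $M$ be analytic, and either Riemannian or Lorentzian with timelike boundary. Near $\partial M$ in $\tM$ we have
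\[
g=dr^2+h(r),\qquad M=\{r\ge0\},\qquad \sff=-\tfrac12\partial_rh|_{r=0}.
\]
A geodesic $(x(s),r(s))$ satisfies
\begin{equation}\label{eq:r}
\ddot r=\tfrac12\partial_rh(\dot x,\dot x).
\end{equation}
By analyticity, a geodesic of $\tM$ either lies in $\partial M$ or meets it at a discrete set of times. We call these times its \emph{contacts}. The geodesic flow of $\tM_j$ is denoted $\Phi^j_s$, and its geodesics $\gamma^j_\xi$.

Let $\varphi_0:\partial M_1\to\partial M_2$ be an analytic diffeomorphism, which we use to identify the boundaries. For $x\in\partial M_1$, let $f_x$ be the germ at $x$ of the map from $\tM_1$ to $\tM_2$ given in normal coordinates by $(y,r)\mapsto(\varphi_0(y),r)$.

\begin{df}
A point $x\in\partial M_1$ is \emph{matched} if $f_x$ is the germ of an isometry.
\end{df}

Equivalently, all the analytic tensor fields $\partial_r^k(h_1-h_2)|_{r=0}$ vanish near $x$. Hence the matched points form a union of components of $\partial M_1$.

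\subsection{Continuation of isometries}
Let $N_1,N_2$ be analytic semi-Riemannian manifolds of the same dimension, without boundary. Near any point $p$, a local isometry satisfies
\begin{equation}\label{eq:exp}
\psi=\exp_{\psi(p)}\circ\, d\psi_p\circ\exp_p^{-1},
\end{equation}
so it is analytic. Let $Z$ be the space of germs of local isometries from $N_1$ to $N_2$. A basic open set consists of all germs of one local isometry. The identity theorem makes $Z$ Hausdorff, and the maps sending a germ to its source and to its target are local homeomorphisms.

A \emph{continuation} along a path $\alpha$ in $N_1$ is a continuous path $\psi_s\in Z$ with source $\alpha(s)$. It is determined by any one of its values. Its \emph{image} is the path $s\mapsto\psi_s(\alpha(s))$.

\begin{lm}\label{lm:cont}
Let $\alpha_k\to\alpha$ uniformly on $[0,1]$, and let $\psi^k_0\to\psi_0$ in $Z$ have sources $\alpha_k(0)$ and $\alpha(0)$.
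\begin{enumerate}
\item[(a)] If $\psi_0$ continues along $\alpha$, then $\psi_0^k$ continues along $\alpha_k$ for large $k$, and $\psi^k_{s_k}\to\psi_s$ whenever $s_k\to s$.
\item[(b)] Suppose each $\psi^k_0$ continues along $\alpha_k$, with image $\beta_k$ in a fixed compact set, and that $\alpha_k,\beta_k$ are Lipschitz with bounded auxiliary lengths. Then $\psi_0$ continues along $\alpha$.
\item[(c)] If $\alpha$ is a geodesic, and the geodesic with initial velocity $d\psi_0(\dot\alpha(0))$ exists on $[0,1]$, then $\psi_0$ continues along $\alpha$ with that geodesic as image.
\end{enumerate}
\end{lm}
\begin{proof}
A continuation along $\alpha$ is given by a finite chain of local isometries, and the same chain serves for nearby paths. This proves (a).

Along a continuation, $d\psi_s$ is obtained from $d\psi_0$ by parallel transport along the path and its image. So in (b) the differentials are uniformly bounded, by Gronwall's inequality. The right side of \eqref{eq:exp} then represents $\psi^k_s$ on a convex auxiliary ball about $\alpha_k(s)$, of a radius $\delta$ independent of $k$ and $s$. It is a local isometry on the whole ball, by analyticity. For nearby values of $s$ these representatives agree on the intersection of their balls, which is connected. For a fixed large $k$, their germs at $\alpha(s)$ form a continuation of $\psi_0$.

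In (c), as long as the continuation exists, its image is the given geodesic and its differentials are bounded. The same uniform radius lets us continue to $s=1$.
\end{proof}

\section{Exterior time separation function}\label{sec:ext}

Here we prove Theorem \ref{thm:ext}. Write $E=U\setminus K$, and let $t_1,t_2$ be as in (L2). There are three steps.
\begin{enumerate}
\item We show that $\varphi_0$ is an isometry that respects maximizing geodesics, even when they leave $E$.
\item We show that $t_2$ stays bounded above on the image of $K$ under any partial extension.
\item We extend $\varphi_0$ across each level set of $t_1$.
\end{enumerate}

\subsection{Setup}

\begin{lm}\label{lm:max}
The map $\varphi_0$ is an analytic isometry onto an open set, and it preserves time orientation. Let $\gamma:[0,1]\to N_1$ be a maximizing future timelike geodesic with ends in $E$. Then the geodesic $\gamma'$ with initial velocity $d\varphi_0(\dot\gamma(0))$ exists and maximizes on $[0,1]$. Moreover, $\gamma(s)\in E$ if and only if $\gamma'(s)\in\varphi_0(E)$, and in that case $\gamma'(s)=\varphi_0(\gamma(s))$. The same holds for $\varphi_0^{-1}$.
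\end{lm}
\begin{proof}
By strong causality and (L1), nearby points have $d(x,y)>0$ exactly when $w=\exp_x^{-1}y$ is future timelike, and then $d(x,y)^2=-g(w,w)$. Take $y=\exp_x(sv)$ with $v$ future timelike, and let $s\downarrow0$. We get $g_2(d\varphi_0v,d\varphi_0v)=g_1(v,v)$, with $d\varphi_0v$ future pointing. Such $v$ form an open set, so $\varphi_0$ is a local isometry. If $\varphi_0(x)=\varphi_0(y)$, then every $z\gg x$ near $x$ satisfies $z\gg y$, so $y\le x$. By symmetry and causality, $x=y$.

Put $x=\gamma(0)$, $y=\gamma(1)$ and $z=\gamma(\epsilon)$, where $\gamma([0,\epsilon])\subset E$. Follow $\varphi_0\circ\gamma|_{[0,\epsilon]}$ by a maximizing geodesic from $\varphi_0(z)$ to $\varphi_0(y)$. The resulting curve has length
\[
d_1(x,z)+d_1(z,y)=d_2(\varphi_0(x),\varphi_0(y)).
\]
It is therefore an unbroken maximizing geodesic, namely $\gamma'|_{[0,1]}$, and $\gamma'(1)=\varphi_0(y)$. The rest follows by applying this to initial segments of $\gamma$, and then to $\varphi_0^{-1}$ and initial segments of $\gamma'$.
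\end{proof}

We may now assume $K\ne\emptyset$. Choose a compact domain $M\subset U$, not necessarily connected, with smooth boundary $\Sigma$ and with $K\subset M^\circ$. Put $\Sigma'=\varphi_0(\Sigma)$. By (L2), every inextendible timelike curve issuing from a point of $M^\circ$ reaches $\Sigma$.

Call $c\in\R$ \emph{admissible} if $\varphi_0$ extends to a local isometry
\[
\varphi:W_c=E\cup(U\cap\{t_1<c\})\to N_2.
\]
Following past timelike curves, we see that each component of $W_c$ meets $E$. So the extension is unique and preserves time orientation. Every $c\le\min_Kt_1$ is admissible, and by uniqueness so is an increasing limit of admissible numbers.

\subsection{Confinement of the extension}

\begin{lm}\label{lm:parity}
There are $R>0$ and a locally constant function $w:N_2\setminus\Sigma'\to\mathbb Z/2$ such that $w=0$ on $\{t_2\ge R\}$ and $w=1$ on $\varphi_0(M^\circ\setminus K)$.
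\end{lm}
\begin{proof}
Choose $R>\max_{\Sigma'}t_2$. Every loop in $N_2$ is homotopic into the connected set $\{t_2\ge R\}$. Hence its mod $2$ intersection number with the closed hypersurface $\Sigma'$ vanishes. Define $w(q)$ to be the intersection number of $\Sigma'$ with any path from $q$ to $\{t_2\ge R\}$.

Let $x\in M^\circ\setminus K$. Let $m$ maximize $t_1$ on $J^+(x)\cap M$, and take $z\gg m$ in $U$. Then $x\ll z$ and $J^+(z)\cap M=\emptyset$. So $z\in E$ and $d_1(z,\cdot)$ vanishes on $\Sigma$. It follows that $I^+(\varphi_0(z))$ misses $\Sigma'$, and $w(\varphi_0(z))=0$.

Let $\gamma$ be a maximizing geodesic from $x$ to $z$. Its intersection number with $\Sigma$ is $1$. By Lemma \ref{lm:max}, $\gamma'$ meets $\Sigma'$ exactly at the times when $\gamma$ meets $\Sigma$, and equals $\varphi_0\circ\gamma$ near those times. So its intersection number with $\Sigma'$ is also $1$, and $w(\varphi_0(x))=1$.
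\end{proof}

\begin{lm}\label{lm:cross}
If $c$ is admissible, then $\varphi(M^\circ\cap\{t_1<c\})$ misses $\Sigma'$ and lies in $\{t_2<R\}$.
\end{lm}
\begin{proof}
Let $Q$ be the set of points of $M^\circ\cap\{t_1<c\}$ mapped into $\Sigma'$. Since $\varphi_0$ is injective, $Q$ is a relatively closed subset of $K\cap\{t_1<c\}$. Suppose it is nonempty. Choose $q\in Q$ minimizing $t_1$, and write $\varphi(q)=\varphi_0(y)$ with $y\in\Sigma$.

A past timelike curve from $q$ first meets $\Sigma$ at some $x$, and its image shows that $\varphi_0(x)\ll\varphi_0(y)$. Let $\beta:[0,1]\to N_2$ be a maximizing geodesic between these points. Let $\alpha$ be the geodesic with $\alpha(1)=q$ and $d\varphi(\dot\alpha(1))=\dot\beta(1)$. Follow $\alpha$ backward. While it stays in $M$ it cannot cease to exist, and $\varphi\circ\alpha=\beta$. If it stayed in $M^\circ$ on $[0,1]$, then $\alpha(0)$ would be an earlier point of $Q$. So it first meets $\Sigma$ at some $s\in[0,1)$. Lemma \ref{lm:max}, applied to $\varphi_0^{-1}$ and $\beta|_{[s,1]}$, gives $\alpha(1)=y$. This contradicts $q\in K$, so $Q$ is empty.

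Thus $w\circ\varphi$ is locally constant on $M^\circ\cap\{t_1<c\}$. Each point of this set is joined within it to $M^\circ\setminus K$ by a past timelike curve. Hence $w\circ\varphi=1$, and so $t_2\circ\varphi<R$.
\end{proof}

\subsection{Analytic isometry}

\begin{pp}\label{pp:sweep}
Every $c\in\R$ is admissible.
\end{pp}
\begin{proof}
It suffices to show that if $c$ is admissible, then so is some larger number.

Let $p\in K\cap\{t_1=c\}$, and let $\alpha:[0,1]\to M^\circ$ be a future timelike geodesic ending at $p$. By Lemma \ref{lm:cross}, $t_2$ is bounded along the timelike geodesic $\varphi\circ\alpha|_{[0,1)}$, which therefore extends to $[0,1]$. By Lemma \ref{lm:cont}(c), $\varphi$ continues along $\alpha$ to a local isometry $\varphi_p$ on a neighborhood $B_p\subset U$ of $p$. Take $B_p$ to be a ball in a chart having $t_1$ as a coordinate. Then $\varphi_p=\varphi$ on the connected set $B_p\cap\{t_1<c\}$.

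Fix $x_p\in E$ with $x_p\ll p$. As $q$ decreases to $p$ along a timelike curve, the compact sets $J^-(q)\cap\{t_1\ge c\}$ decrease to $\{p\}$. So $p$ has an open neighborhood $V_p\subset B_p\cap I^+(x_p)$ such that
\begin{equation}\label{eq:cap}
J^-(q)\cap\{t_1\ge c\}\subset B_p\qquad\text{for all }q\in V_p.
\end{equation}
We claim that $\varphi$ and the maps $\varphi_p|_{V_p}$ agree on overlaps. Only points $q$ with $t_1(q)\ge c$ need to be checked.

Let $q\in V_p\cap V_{p'}$. By \eqref{eq:cap}, a past timelike curve from $q$ stays in $B_p\cap B_{p'}$ until just after it enters $\{t_1<c\}$. There $\varphi_p=\varphi_{p'}$, so $\varphi_p(q)=\varphi_{p'}(q)$ by analyticity.

Let $q\in V_p\cap E$, and let $\gamma:[0,1]\to N_1$ be a maximizing geodesic from $x_p$ to $q$. By \eqref{eq:cap}, there is $s_1$ with $t_1(\gamma(s_1))<c$ and $\gamma([s_1,1])\subset B_p$. Going backward from $s_1$, the geodesic must meet $E$ before it can leave $U$, and $\gamma(0)\in E$. So there is $s_0\le s_1$ with $\gamma(s_0)\in E$ and $\gamma([s_0,s_1])\subset U\cap\{t_1<c\}$. The curves $\varphi\circ\gamma|_{[s_0,s_1]}$ and $\varphi_p\circ\gamma|_{[s_1,1]}$ form one geodesic, with initial velocity $d\varphi_0(\dot\gamma(s_0))$. By Lemma \ref{lm:max} it ends at $\varphi_0(q)$. Hence $\varphi_p(q)=\varphi_0(q)$.

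We have extended $\varphi$ to an open set containing $E$ and $K\cap\{t_1\le c\}$. As $K$ is compact, this set contains $W_{c+\epsilon}$ for some $\epsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
Proposition \ref{pp:sweep} gives a unique local isometry $\varphi:U\to N_2$ extending $\varphi_0$. Suppose $\varphi(p)=\varphi(q)$. We may choose $M$ with $p,q\in M^\circ$. Take timelike geodesics from $p$ and $q$ whose initial velocities have the same image. By Lemma \ref{lm:cross}, both first reach $\Sigma$ when their common image first reaches $\Sigma'$. Since $\varphi_0$ is injective, they arrive at the same point with the same velocity. Hence $p=q$.

A maximizing timelike geodesic between points of $U$ splits into finitely many pieces, each of which either lies in $U$ or has both ends in $E$. The reverse triangle inequality gives $d_2(\varphi(p),\varphi(q))\ge d_1(p,q)$. The same argument for $\varphi^{-1}$ gives equality.

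For the last assertion, note that the compact sets $K'$ and $\varphi(K)$ are both open in $N_2\setminus\varphi_0(E)$, and that they have the same boundary $\varphi(\partial K)$ in $N_2$. Each point of either set is joined within that set to this boundary by a path. Hence the two sets coincide.
\end{proof}

\section{Interior and complete scattering information}\label{sec:info}

In Sections \ref{sec:info}--\ref{sec:scat}, unless stated otherwise, $M_1$ and $M_2$ are analytic Lorentzian manifolds of dimension $n\ge3$ with timelike boundary, and each is non-trapping or globally hyperbolic. The space $Z$ consists of germs from $\tM_1$ to $\tM_2$.

\subsection{Transversal chords}
Let $\cO_j\subset\partial TM_j$ be the set of initial vectors of chords that are transversal to the boundary at both ends. It is open. On it $S_j=S_j^{in}$, the maps $S_j$ and $\tau_j$ are analytic, and $S_j$ is a diffeomorphism onto the open set $-\cO_j$. We use the data only through the following symmetric condition:
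\begin{enumerate}
\item[(T)] $\varphi_0$ is an isometry, $\cO_1$ and $\cO_2$ contain the same null vectors, and $S_1=S_2$ in a neighborhood of each of these vectors.
\end{enumerate}

\begin{lm}\label{lm:T}
If the interior or the complete scattering relations agree near the light cone, then {\rm(T)} holds.
\end{lm}
\begin{proof}
Let $\xi\in\cO_1$ be null, and put $\eta=S_1(\xi)$. In the interior case $S_2^{in}(\xi)=\eta$ is transversal, so $\xi\in\cO_2$. In the complete case $S_2(\xi)=\eta$. If $\gamma^2_\xi$ touched the boundary on the way, its velocity $\zeta$ there would be null and tangent, with $S_1(\zeta)=S_2(\zeta)=\eta$. But the only vectors of $\partial TM_1$ that flow to $\eta$ within $M_1$ are $\xi$ and $\eta$. So again $\xi\in\cO_2$. The converse follows by symmetry. Finally, the analytic maps $S_1,S_2$ agree on the timelike vectors near $\xi$, and hence on a neighborhood of $\xi$.
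\end{proof}

\subsection{The first variation of the travel time}
On $\partial TM_j$ put $H(\xi)=g_j(\xi,\xi)$, and define the one-form $\theta_\xi(V)=g_j(\xi,d\pi V)$, where $\pi$ is the base projection. Both are determined by the boundary metric. The first variation of energy gives, in any signature,
\begin{equation}\label{eq:var}
S_j^*\theta-\theta=H\,d\tau_j+\tfrac12\tau_j\,dH\qquad\text{on }\cO_j,
\end{equation}
see \cite[Proposition 6.1]{YZ}. Indeed, if $J$ is the Jacobi field of a variation $V$, then $g(J,\dot\gamma)$ has constant derivative $\frac12dH(V)$, and the endpoint moves with velocity $J(\tau_j)+d\tau_j(V)\dot\gamma$.

\begin{lm}\label{lm:time}
Under {\rm(T)}, $\tau_1=\tau_2$ near every null vector of $\cO_1$.
\end{lm}
\begin{proof}
By \eqref{eq:var}, $u=\tau_1-\tau_2$ satisfies $2H\,du+u\,dH=0$ there, so $d(Hu^2)=0$. As $H$ vanishes at the given vector, $Hu^2=0$ near it. The set $\{H\neq0\}$ is dense, so $u=0$.
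\end{proof}

\subsection{Geodesics that touch the boundary}

\begin{lm}\label{lm:limit}
Let $\gamma_{\xi_k}:[0,T_k]\to M_j$ be null chords such that $\xi_k\to\xi\ne0$, $T_k\to T<\infty$, and the terminal points converge. Then $\gamma_\xi$ exists on $[0,T]$ and lies in $M_j$ there.
\end{lm}
\begin{proof}
Since $M_j$ is closed in $\tM_j$, only existence needs proof. In the non-trapping case $\gamma_\xi(b)\notin M_j$ for some $b>0$, so $T_k<b$ for large $k$. In the globally hyperbolic case the chords lie in one compact set. So does $\gamma_\xi$ at all times below $T$ at which it exists. It has finite auxiliary length there, and extends to $[0,T]$ by (L1).
\end{proof}

\begin{pp}\label{pp:pass}
Assume {\rm(T)}. Let $\gamma:[0,b]\to M_1$ be a null geodesic with ends on $\partial M_1$, such that $\gamma(s)\notin M_1$ for small $s<0$. If one end is matched, then so is the other, and $f_{\gamma(0)}$ continues along $\gamma$ to $f_{\gamma(b)}$, with image in $M_2$.
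\end{pp}
\begin{proof}
First let $\gamma$ be a transversal chord. Reversing it if necessary, assume $\gamma(0)$ is matched. By (T) and Lemma \ref{lm:time}, $\dot\gamma(0)$ also starts a chord of $M_2$ with travel time $b$. By Lemma \ref{lm:cont}(c), $f_{\gamma(0)}$ continues to a germ $\psi$ at $\gamma(b)$. Isometries commute with geodesic flows, so for $\xi\in\partial TM_1$ near $\dot\gamma(0)$,
\[
d\psi(S_1(\xi))=\Phi^2_{\tau_1(\xi)}(\xi)=S_2(\xi).
\]
Here $S_1=S_2$, and the vectors $S_1(\xi)$ fill an open subset of $\partial TM_1$. So near $\gamma(b)$, $\psi$ restricts to $\varphi_0$ on the boundary and, by linearity, preserves the inward unit normal. Thus $\psi=f_{\gamma(b)}$.

Now let $\gamma$ be general, with contacts $0=s_0<\dots<s_m=b$. The null vectors of $\tM_1$ form a manifold of dimension $2n-1$, and those tangent to $\partial M_1$ form one of dimension $2n-3$. The flow-out of the latter has measure zero. So we can choose null geodesics $\gamma_k\to\gamma$ on $[-\epsilon,b]$ that are nowhere tangent to $\partial M_1$, and for which $\gamma_k(-\epsilon)$ and $\gamma_k(b)$ lie outside $M_1$.

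For large $k$, the midpoint of $[s_{i-1},s_i]$ belongs to the parameter interval $I_{k,i}$ of a transversal chord of $\gamma_k$. Along a subsequence, $I_{k,i}$ converges to an interval $I_i$ whose ends are contacts of $\gamma$. Two such intervals coincide or have disjoint interiors, and together they cover $[0,b]$.

The matched set is open and closed in $\partial M_1$. So by the first case, if one end of $\gamma|_{I_i}$ is matched then both are. It follows that all these ends are matched. Lemma \ref{lm:limit}, applied to the corresponding chords of $M_2$, and Lemma \ref{lm:cont}(c) give a continuation along $\gamma|_{I_i}$ of the germ $f_x$ at its initial point $x$, with image in $M_2$. By Lemma \ref{lm:cont}(a) and the first case, it arrives at the germ $f_y$ at the terminal point $y$. Concatenating these continuations finishes the proof.
\end{proof}

\section{Determination of jet}\label{sec:jet}

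The first two lemmas of this section are local, and hold also in Riemannian signature. For nearby points of $\tM_j$ put $\sigma_j(x,y)=g_j(\exp_x^{-1}y,\exp_x^{-1}y)$. This function is analytic near the diagonal.

\begin{lm}\label{lm:world}
Identify the boundaries by an analytic diffeomorphism. Let $v_0\in T_{x_0}\partial M_1$ satisfy $\sff_1(v_0,v_0)\,\sff_2(v_0,v_0)>0$. If $\sigma_1=\sigma_2$ on an open subset of $\partial M_1\times\partial M_1$ whose closure contains $(x_0,x_0)$, then $x_0$ is matched.
\end{lm}
\begin{proof}
By analyticity, $\sigma_1=\sigma_2$ on $V\times V$ for a coordinate ball $V\subset\partial M_1$ about $x_0$. The leading term of $\sigma_j(x,x+\epsilon v)$ gives $h_1(0)=h_2(0)$ on $V$. If $x_0$ is not matched, then $h_2-h_1=r^ka+O(r^{k+1})$, with $k\ge1$ and an analytic symmetric tensor $a\not\equiv0$ on $V$.

For $0\le\lambda\le1$, the metric $g^\lambda=(1-\lambda)g_1+\lambda g_2$ is nondegenerate near $x_0$, and its second fundamental form is $\sff^\lambda=(1-\lambda)\sff_1+\lambda\sff_2$. Let $\gamma^\lambda$ be its short geodesic from $x$ to $x+\epsilon v$, parametrized on $[0,1]$. By \eqref{eq:r},
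\[
\dot\gamma^\lambda=\epsilon v+O(\epsilon^2),\qquad r(\gamma^\lambda(s))=\tfrac12\epsilon^2s(1-s)\,\sff^\lambda(v,v)+O(\epsilon^3).
\]
Geodesics are critical points of the energy with fixed ends. Therefore
\begin{align*}
0=(\sigma_2-\sigma_1)(x,x+\epsilon v)&=\int_0^1\!\!\int_0^1(g_2-g_1)(\dot\gamma^\lambda,\dot\gamma^\lambda)\,ds\,d\lambda\\
&=c_k\,\epsilon^{2k+2}\,a(v,v)\int_0^1\sff^\lambda(v,v)^k\,d\lambda+O(\epsilon^{2k+3}),
\end{align*}
with $c_k>0$. For $(x,v)$ near $(x_0,v_0)$ the last integrand never vanishes. So $a(v,v)=0$ on an open subset of $TV$. This forces $a\equiv0$, a contradiction.
\end{proof}

Now let $\varphi_0$ be an isometry, and let $\zeta_0\in T_{x_0}\partial M_1$ satisfy $\sff_1(\zeta_0,\zeta_0)\ne0$. For $\xi\in\partial TM_1$ near $\zeta_0$, with tangential part $\xi'$, equation \eqref{eq:r} gives
\[
r(\gamma^j_\xi(s))=sR_j(s,\xi),\qquad R_j(s,\xi)=dr(\xi)-\tfrac s2\sff_j(\xi',\xi')+O(s^2).
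\]
Let $s=\rho(\xi)$ be the unique small solution of $R_1(s,\xi)=0$. It is analytic near $\zeta_0$, and so is the involution $\iota(\xi)=\Phi^1_{\rho(\xi)}(\xi)$ of $\partial TM_1$. If $\zeta_0$ is strictly convex, the arc from $\xi$ to $\iota(\xi)$ lies in $M_1$. If $\sff_1(\zeta_0,\zeta_0)<0$, the arc runs outside $M_1$, and is not measured directly.

\begin{lm}\label{lm:fold}
Suppose that
\begin{equation}\label{eq:fold}
\Phi^2_{\rho(\xi)}(\xi)=\iota(\xi)
\end{equation}
on an open subset of $\partial TM_1$ whose closure contains $\zeta_0$. Then $x_0$ is matched.
\end{lm}
\begin{proof}
By analyticity, \eqref{eq:fold} holds near $\zeta_0$. For $\xi=\zeta_0+\epsilon\partial_r$ with small $\epsilon\ne0$, both $R_1$ and $R_2$ then vanish at $s=\rho(\xi)\ne0$. Subtracting, dividing by $s$, and letting $\epsilon\to0$ gives $\sff_1(\zeta_0,\zeta_0)=\sff_2(\zeta_0,\zeta_0)$.

Let $y=x+\epsilon v$ in boundary coordinates, with $(x,v)$ near $(x_0,\zeta_0)$ and $\epsilon>0$ small. The vector $\xi=\epsilon^{-1}(\exp_x^{g_1})^{-1}y$ is near $\zeta_0$, and $\rho(\xi)=\epsilon$. By \eqref{eq:fold}, $\sigma_1(x,y)=\epsilon^2H(\xi)=\sigma_2(x,y)$. Now apply Lemma \ref{lm:world}.
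\end{proof}

\begin{pp}\label{pp:jet}
Assume {\rm(T)}. If a null vector $\zeta\in T\partial M_1$ escapes, then its base point is matched.
\end{pp}
\begin{proof}
Let $G$ be the set of escaping null vectors tangent to $\partial M_1$. Escaping is an open condition, so $G$ is an analytic manifold of dimension $2n-3$. Let $G_0\subset G$ be the zero set of $v\mapsto\sff_1(v,v)$.

The set $G_0$ has empty interior. Otherwise, a null geodesic of $\partial M_1$ with initial velocity in that interior would be a geodesic of $\tM_1$ for a short time. By analyticity the latter geodesic would never leave $\partial M_1$, although it escapes. As the zero set of a nontrivial analytic function, $G_0$ lies in a countable union of submanifolds of dimension $2n-4$. We may move $\zeta$ slightly, so we assume $\zeta\notin G_0$.

\emph{Case 1: $\sff_1(\zeta,\zeta)>0$.} Take $\zeta_0=\zeta$. Strictly inward vectors $\xi$ near $\zeta_0$ belong to $\cO_1$, with $\tau_1(\xi)=\rho(\xi)$. By (T) and Lemma \ref{lm:time}, \eqref{eq:fold} holds near each such $\xi$ that is null. These vectors accumulate at $\zeta_0$, so Lemma \ref{lm:fold} applies.

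\emph{Case 2: $\sff_1(\zeta,\zeta)<0$.} By \eqref{eq:r}, the geodesic vector field is not tangent to $G$ at $\zeta$. So the flow-out of any neighborhood of $\zeta$ in $G$ contains a submanifold of dimension $2n-2$. The flow-out of $G_0$ has Hausdorff dimension at most $2n-3$. Moving $\zeta$ again, we may therefore assume that its orbit misses $G_0$.

Follow $\gamma^1_\zeta$ up to its exit time $b>0$. At a tangency in $(0,b]$ the velocity lies in $G\setminus G_0$, and the geodesic arrives from $M_1$. So $\sff_1<0$ there, and the geodesic does not exit. Hence the exit is transversal. Let $\zeta_0$ be the velocity at the last tangency in $[0,b)$, and $x_0$ its base point. It suffices to show that $x_0$ is matched. Indeed, Proposition \ref{pp:pass}, applied twice to the reversed geodesic, then shows that the exit point and the base point of $\zeta$ are matched.

For all $\xi\in\partial TM_1$ near $\zeta_0$, including outward ones, $\gamma^1_\xi$ crosses $\partial M_1$ near the exit point at a time $T(\xi)$ that is analytic in $\xi$. Since $\xi$ and $\iota(\xi)$ lie on one orbit,
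\begin{equation}\label{eq:Tiota}
T(\iota(\xi))=T(\xi)-\rho(\xi).
\end{equation}
If $\xi$ is strictly inward, then $\dot r(0)>0$, and $\ddot r>0$ for a uniform short time. After that $\gamma^1_\xi$ stays close to $\gamma^1_{\zeta_0}$. So $\xi\in\cO_1$ and $\tau_1(\xi)=T(\xi)$. By (T) and Lemma \ref{lm:time},
\begin{equation}\label{eq:long}
\Phi^2_{T(\xi)}(\xi)=\Phi^1_{T(\xi)}(\xi)
\end{equation}
near every strictly inward null vector close to $\zeta_0$. By Lemma \ref{lm:limit}, $\gamma^2_{\zeta_0}$ exists on $[0,T(\zeta_0)]$. Both sides of \eqref{eq:long} are thus analytic in a full neighborhood of $\zeta_0$, and they agree there. Applying this to $\iota(\xi)$ and to $\xi$, and using \eqref{eq:Tiota}, we find
\[
\Phi^2_{T(\xi)-\rho(\xi)}(\iota(\xi))=\Phi^1_{T(\xi)}(\xi)=\Phi^2_{T(\xi)}(\xi).
\]
Flowing backward gives \eqref{eq:fold}, and Lemma \ref{lm:fold} applies.
\end{proof}

Conjugate points play no role here, because along the long geodesic we invert the geodesic flow rather than the exponential map.

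\section{Scattering rigidity}\label{sec:scat}

\subsection{Non-trapping case}\label{sec:nt}

\begin{proof}[Proof of Theorem \ref{thm:nt}]
By Lemma \ref{lm:T} and Proposition \ref{pp:jet}, (T) holds and every boundary point is matched. For a null vector $\xi\in T_pM_1$, let $[a,b]\ni0$ be the maximal interval on which $\gamma_\xi$ lies in $M_1$. By Proposition \ref{pp:pass}, there is a continuation along $\gamma_\xi|_{[a,b]}$ that has image in $M_2$ and equals $f_{\gamma_\xi(c)}$ at every contact $c$. Let $\Psi(\xi)\in Z$ be its value at time $0$. Then $\Psi(-\xi)=\Psi(\xi)$.

The map $\Psi$ is continuous. Indeed, if $\xi_k\to\xi$, then any subsequence of the entry times $a_k$ has a further subsequence converging to a contact $c\in[a,0]$ of $\gamma_\xi$. Along it, Lemma \ref{lm:cont}(a) gives $\Psi(\xi_k)\to\Psi(\xi)$.

The germs with source $p$ form a discrete set, and the null cone at $p$ is connected modulo sign, as $n\ge3$. So $\Psi(\xi)$ depends only on $p$. We obtain a continuous section of $Z$ over $M_1$, and hence a local isometry $\varphi:M_1\to M_2$ equal to $f_x$ near each boundary point $x$. Exchanging the manifolds gives a map in the other direction. Both compositions are the identity near the boundary, and hence everywhere by analyticity.
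\end{proof}

\subsection{Globally hyperbolic case}\label{sec:gh}
Theorem \ref{thm:gh} follows from Lemma \ref{lm:T}, Proposition \ref{pp:jet} and the next result, which we also use in Section \ref{sec:bdry}.

\begin{pp}\label{pp:gh}
Let $M_1,M_2$ be globally hyperbolic. Assume {\rm(T)}, and suppose each component of $D(M_1)$ contains a matched point. Then $\varphi_0$ extends to an analytic isometry $D(M_1)\to D(M_2)$.
\end{pp}

We will continue the boundary germs along all causal curves between boundary points. If this failed, a fastest curve on which it failed would be a null chord, contradicting Proposition \ref{pp:pass}.

Assume the hypotheses of Proposition \ref{pp:gh}, and take $N_j$ and $t_j$ as in Section \ref{sec:lor}. The \emph{duration} of a future causal curve $\alpha:[0,1]\to M_1$ is $t_1(\alpha(1))-t_1(\alpha(0))$. Put
\[
B=\{f_x:x\text{ matched}\},\qquad Z_\partial=\{\psi\in Z:\text{source in }\partial M_1\text{ or target in }\partial M_2\}.
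\]
The set $Z_\partial$ is closed in $Z$. The set $B$ is closed because the matched set is closed and $Z$ is Hausdorff. It is open in $Z_\partial$ because $f_x$ preserves $r$. For the same reason:
\begin{enumerate}
\item[($*$)] if $\psi\in B$, or if the target of $\psi$ lies in $M_2^\circ$, then every germ near $\psi$ with source in $M_1$ has its target in $M_2$.
\end{enumerate}
A \emph{lift} of a causal curve in $M_1$ is a continuation along it that starts in $B$ and has image in $M_2$.

\begin{lm}\label{lm:end}
If $\psi_s$ is a lift of a causal curve and $\psi_1\in Z_\partial$, then $\psi_1\in B$.
\end{lm}
\begin{proof}
Suppose there is a counterexample. Reversing time orientations if necessary, assume that the curve and its image are future pointing. They lie in compact sets of the form
\begin{equation}\label{eq:C}
C_j=M_j\cap J^-_{N_j}(y_j)\cap\{t_j\ge c_j\}.
\end{equation}
Consider all counterexamples whose curve lies in $C_1$, whose image lies in $C_2$, and for which both are future pointing. Take a sequence whose durations tend to the infimum, and a limit curve $\alpha$. By Lemma \ref{lm:cont}(b) and (a), $\alpha$ has a lift $\psi_s$ with image $\beta\subset C_2$, and $\psi_1$ lies in the closed set $Z_\partial\setminus B$. In particular $\alpha$ is not constant, and it is a counterexample of least duration.

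We have $\psi_s\notin Z_\partial$ for $0<s<1$. Otherwise the part after $s$, if $\psi_s\in B$, or the part before $s$, if not, would be a counterexample of smaller duration.

Suppose $\alpha$ is a null pregeodesic, transversal to the boundary at $\alpha(0)$. Then so is $\beta$, and at least one of them ends on the boundary. Proposition \ref{pp:pass}, applied to $\alpha$ or, with the manifolds exchanged, to $\beta$, gives $\psi_1\in B$. This is a contradiction.

Otherwise, Lemma \ref{lm:short} gives future causal curves $\alpha_k\to\alpha$ that start on $\partial M_1$ and equal $\alpha$ on some interval $[b,1]$ with $b<1$. For large $k$, both $t_1$ and $t_2\circ f_{\alpha(0)}$ are larger at $\alpha_k(0)$ than at $\alpha(0)$. By Lemma \ref{lm:cont}(a), $f_{\alpha_k(0)}$ continues along $\alpha_k$, and this continuation equals $\psi_s$ on $[b,1]$. Its image on $[0,b]$ lies in $M_2$ by ($*$). By \eqref{eq:C}, the curve and its image lie in $C_1$ and $C_2$. So $\alpha_k$ is a counterexample of smaller duration, again a contradiction.
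\end{proof}

\begin{lm}\label{lm:lift}
Every causal curve in $M_1$ from a matched point $x$ to a point $y\in\partial M_1$ has a lift. The point $y$ is matched, and the lift ends at $f_y$.
\end{lm}
\begin{proof}
The second sentence follows from the first and Lemma \ref{lm:end}. Among curves from a matched point to the boundary, having a lift is an open condition for uniform convergence, also at constant curves. Indeed, by Lemma \ref{lm:end}, every germ along a lift satisfies the hypothesis of ($*$), and Lemma \ref{lm:cont}(a) applies.

Suppose some such curve has no lift. We may assume it is future pointing, and it lies in a set $C_1$ as in \eqref{eq:C}. By openness and a limit curve argument, there is a curve $\alpha$ of least duration among the future pointing ones in $C_1$ without a lift. It does not meet $\partial M_1$ between its ends. Otherwise its first part would have a lift ending in $B$, its second part would have a lift, and we could concatenate them. By Proposition \ref{pp:pass}, $\alpha$ is not a null pregeodesic transversal to the boundary at $\alpha(0)$.

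Lemma \ref{lm:short} now gives curves $\alpha_k\to\alpha$ in $C_1$ of smaller duration, which therefore have lifts. By Lemma \ref{lm:end}, their images are causal curves in $M_2$ from $\varphi_0(\alpha_k(0))$ to $\varphi_0(\alpha(1))$. So the images lie in a compact set and have bounded auxiliary length. By Lemma \ref{lm:cont}(b) and (a), $\alpha$ has a lift, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pp:gh}]
Let $x\ll p\ll y$ with $x,y\in\partial M_1$. By Lemma \ref{lm:lift}, $x$ is matched if and only if $y$ is. So either all boundary points chronologically related to $p$ are matched, or none is. Since $\ll$ is open, the same alternative holds throughout a component of $D(M_1)$. For $p\in\partial M_1$, the first alternative holds exactly when $p$ is matched. Hence every boundary point is matched.

For $p\in D(M_1)$, choose a future timelike curve $\alpha^-$ from $\partial M_1$ to $p$, and another, $\alpha^+$, from $p$ to $\partial M_1$. Let $\Psi(p)$ be the value at $p$ of the lift of their concatenation. Both ends of this lift lie in $B$. So $\Psi(p)$ is determined by $\alpha^-$ alone, and also by $\alpha^+$ alone. It therefore depends on neither.

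Near an interior point we can move the end of $\alpha^-$, so $\Psi$ is continuous there by Lemma \ref{lm:cont}(a). Near a boundary point $x$ we can take $\alpha^-$ short, so $\Psi$ consists of germs of $f_x$. Thus $\Psi$ defines a local isometry $\varphi$ extending $\varphi_0$. The image of the lift is a timelike curve through $\varphi(p)$ with ends on $\partial M_2$, so $\varphi(p)\in D(M_2)$. The inverse germs form a lift of this image curve, with the manifolds exchanged. So the same construction from $M_2$ to $M_1$ produces the inverse of $\varphi$.
\end{proof}

\subsection{Riemannian setting}

\begin{proof}[Proof of Theorem \ref{thm:riem}]
(a) The products $M_j=(\R\times X_j,-dt^2+g_j)$ are globally hyperbolic, and $D(M_j)=M_j$ is connected. The lens data of $X_j$ determine the scattering relation of $M_j$ on all vectors with nonzero spatial part. An escaping vector tangent to $\partial X_1$ gives an escaping null vector tangent to $\partial M_1$. Theorem \ref{thm:gh} yields an isometry $M_1\to M_2$ extending $\mathrm{id}\times\varphi_0$. It preserves $t$ near the boundary, and hence everywhere. Restrict it to $\{t=0\}$.

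(b) All chords are transversal, so $\cO_1=\cO_2$. By (a), it suffices to show that $u=\tau_2-\tau_1$ vanishes on the unit vectors of this set. By \eqref{eq:var}, $u$ is locally constant on them. The strictly inward unit vectors near a unit tangent vector $\zeta_0$ form a connected subset of $\cO_1$, on which $\tau_j(\xi)\to0$ as $\xi\to\zeta_0$. So $u=0$ there, and Lemma \ref{lm:fold} shows that every boundary point is matched.

Suppose $u(\xi_0)=c\ne0$ for a unit vector $\xi_0$. By symmetry we may assume $c>0$. By Lemma \ref{lm:cont}(c), the boundary germ continues along the chord of $X_1$ with initial vector $\xi_0$ to a germ $\psi$ at its end $y$, and $p=\psi(y)$ is interior to $X_2$. A unit vector $w$ at $y$ near $S_1(\xi_0)$ has the form $S_1(\xi)$ with $\xi$ near $\xi_0$. Then
\[
\Phi^2_c(d\psi(w))=\Phi^2_{\tau_1(\xi)+c}(\xi)=S_2(\xi)=w,\qquad\text{so}\qquad\gamma^2_{-w}(c)=p.
\]
Let $A$ be the set of strictly inward unit vectors $v$ at $y$ with $\gamma^2_v((0,c])\subset X_2^\circ$. It is open in the unit sphere. Let $A_0$ be its component containing $-S_1(\xi_0)$. By analyticity, $\gamma^2_v(c)=p$ for all $v\in A_0$.

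If $v\in\overline{A_0}$, then $\gamma^2_v|_{[0,c]}$ lies in $X_2$ and ends at the interior point $p$. By strict convexity it is nowhere tangent to the boundary. Hence $v\in A$, and so $v\in A_0$. Thus $A_0$ is open and closed in the connected unit sphere. This is impossible, because it contains no outward vector.
\end{proof}

\section{Boundary rigidity}\label{sec:bdry}

\begin{proof}[Proof of Theorem \ref{thm:bdry}]
By Proposition \ref{pp:gh}, it suffices to show that all boundary points are matched and that (T) holds.

\emph{The boundary jet.} Let $(x_0,v_0)$ be one of the given strictly convex vectors. After a sign change and a perturbation, it is future timelike for $g_1$. Let $y=x+\epsilon v$ in boundary coordinates, with $(x,v)$ near $(x_0,v_0)$ and $\epsilon>0$ small. By \eqref{eq:r}, the short $g_j$-geodesic from $x$ to $y$ lies in $M_j$. Strong causality and (L1) give $d_1(x,y)^2=-\sigma_1(x,y)>0$. Then $d_2(x,y)>0$, and for the same reason $d_2(x,y)^2=-\sigma_2(x,y)$. By Lemma \ref{lm:world}, $x_0$ is matched. So all boundary points are matched, and $\varphi_0$ is an isometry. It preserves time orientation, since it preserves $d$ and the spacetimes are causal.

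\emph{Condition {\rm(T)} in case {\rm(b)}.} All strictly inward null vectors lie in $\cO_1\cap\cO_2$. Those at a point $x$ with a given time orientation form a connected set. Near the almost tangent ones, chords are short and are mapped to chords by $f_x$, so $S_1=S_2$. By analyticity, $S_1=S_2$ on the component of $\cO_1\cap\cO_2$ containing this connected set.

\emph{Condition {\rm(T)} in case {\rm(a)}.} By (L3) and limit curves, boundary points satisfy $x\le y$ if and only if $d(x,y')>0$ for boundary points $y'$ arbitrarily near $y$. So the two causal relations agree on the boundary.

Let $\gamma_1:[0,1]\to M_1$ be a transversal future null chord from $x_0$ to $y_0$. Then there is a causal curve $\gamma_2$ from $x_0$ to $y_0$ in $M_2$. Since $\gamma_1$ is the only such curve in $M_1$, the curve $\gamma_2$ contains no other boundary point, and $d_2(x_0,y_0)=0$. By (L1) and (L3), $\gamma_2$ is a null chord. Parametrize it affinely on $[0,1]$.

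Both chords are free of conjugate points. For boundary pairs $(x,y)$ near $(x_0,y_0)$, let $\xi_j(x,y)$ be the analytic branch of $\exp_x^{-1}y$ near $\dot\gamma_j(0)$, and put $e_j=g_j(\xi_j,\xi_j)$. The first variation formula gives
\begin{equation}\label{eq:de}
d_xe_j(w)=-2g_j(\xi_j,w),\qquad d_ye_j(w)=2g_j(\Phi^j_1(\xi_j),w)
\end{equation}
for $w$ tangent to the boundary. The map $\exp_{x_0}$ is injective and nonsingular along the segment from $0$ to $\dot\gamma_j(0)$. So a fixed neighborhood of $\gamma_j$ lies in a normal neighborhood of every $x$ near $x_0$. By limit curves and the uniqueness of $\gamma_j$, all causal curves in $M_j$ from $x$ to $y$ lie in it. Thus (L1) gives
\begin{equation}\label{eq:upper}
x\le y\quad\Longrightarrow\quad 0\le d_j(x,y)^2\le-e_j(x,y).
\end{equation}

Suppose $w=\dot\gamma_2(0)$ were tangent to the boundary. The first part of the proof of Lemma \ref{lm:short} gives boundary points $x_\epsilon=x_0+\epsilon w+O(\epsilon^2)$ with $x_\epsilon\le y_0$. So $e_1(x_\epsilon,y_0)\le0$ for small $\epsilon>0$. But $w$ and $\dot\gamma_1(0)$ are nonparallel future null vectors, so $d_xe_1(w)>0$ by \eqref{eq:de}, while $e_1(x_0,y_0)=0$. This is a contradiction. Reversing time, we see that $\gamma_2$ is transversal at $y_0$ too.

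The vectors $\xi_j(x,y)$ therefore start chords of $M_j$, and with \eqref{eq:upper} we obtain $d_j^2=\max(-e_j,0)$. So $e_1=e_2$ where $e_1<0$, and hence near $(x_0,y_0)$ by analyticity. By \eqref{eq:de}, the inward vectors $\xi_1$ and $\xi_2$ have the same tangential part. They also have the same squared norm, so they are equal. The same holds for the terminal velocities. Positive multiples of the vectors $\xi_1(x,y)$ fill a neighborhood of $\dot\gamma_1(0)$, so $S_1=S_2$ there. Reversing the chords and exchanging the manifolds gives (T).
\end{proof}

\appendix

\section{Shortening causal curves}

\begin{lm}\label{lm:short}
Let $M$ be a globally hyperbolic spacetime with timelike boundary. Let $\alpha:[0,1]\to M$ be a future causal curve, parametrized so that $t$ is affine, with $\alpha(0)\in\partial M$ and $\alpha((0,1))\subset M^\circ$. Suppose $\alpha$ is not a null pregeodesic transversal to $\partial M$ at $\alpha(0)$. Then there are $b<1$ and future causal curves $\alpha_k$ in $M$, converging uniformly to $\alpha$, such that:
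\begin{enumerate}
\item $\alpha_k(0)\in\partial M$, and $\alpha_k=\alpha$ on $[b,1]$;
\item if $u$ is temporal near $\alpha(0)$, then $u(\alpha_k(0))>u(\alpha(0))$ for large $k$.
\end{enumerate}
\end{lm}
\begin{proof}
First suppose $\alpha$ is a null pregeodesic tangent to $\partial M$ at $\alpha(0)$. Then $r(\alpha(\epsilon))=O(\epsilon^2)$. Let $Y$ be a future timelike vector field near $\alpha(0)$ with $dr(Y)>0$. Its integral curve through $\alpha(\epsilon)$ comes from a boundary point $x_\epsilon=\alpha(\epsilon)+O(\epsilon^2)$. Replace $\alpha|_{[0,\epsilon]}$ by this arc. Since
\[
u(x_\epsilon)-u(\alpha(0))=\epsilon\,du(\dot\alpha(0))+O(\epsilon^2),
\]
the resulting curves have the required properties.

Otherwise, by (L1), there is $s_0\in(0,1)$ such that $\alpha$ is not a null pregeodesic on any neighborhood of $s_0$. Fix $b\in(s_0,1)$. For $a<s_0<a'<b$ with $a'-a$ small, (L1) lets us replace $\alpha|_{[a,a']}$ by a timelike geodesic in $M^\circ$. Call the new curve $\mu$. Its auxiliary speed is bounded above and away from zero.

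Let $X$ be a future timelike vector field tangent to $\partial M$, with flow $\Theta$. Take a smooth function $\chi$ with $\chi(s)=e^{Cs}$ on $[0,a]$ and $\chi=0$ on $[a',1]$, and put $\mu_\epsilon(s)=\Theta_{\epsilon\chi(s)}(\mu(s))$. Uniformly almost everywhere,
\[
g(\dot\mu_\epsilon,\dot\mu_\epsilon)=g(\dot\mu,\dot\mu)+\epsilon\big(2\chi'g(X,\dot\mu)+\chi\,(\mathcal L_Xg)(\dot\mu,\dot\mu)\big)+O(\epsilon^2).
\]
Since $g(X,\dot\mu)$ is bounded above by a negative constant, the bracket is at most $-1$ on $[0,a]$ when $C$ is large. On $[a,a']$ the curve $\mu$ is uniformly timelike. So for small $\epsilon>0$, $\mu_\epsilon$ is a future causal curve in $M$, starting at $\Theta_\epsilon(\alpha(0))\in\partial M$. Let $a,a'\to s_0$, and choose $\epsilon\to0$ sufficiently fast.
\end{proof}

\section{Examples}

\begin{example}\label{ex:zoll}
The escape hypothesis in Theorems \ref{thm:gh} and \ref{thm:riem}(a) is needed. We use bands in Zoll's classical surfaces of revolution; compare \cite{CK}. For $|\epsilon|<1$, give $[\pi/4,3\pi/4]\times S^1$ the metric
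\[
(1+\epsilon\cos\vartheta)^2d\vartheta^2+\sin^2\vartheta\,d\phi^2.
\]
By Clairaut's relation, tangent geodesics never leave the band and transversal ones cross it. The length and the change of $\phi$ along a crossing are integrals of $1+\epsilon\cos\vartheta$ against functions of $\sin\vartheta$. So the lens data do not depend on $\epsilon$, whereas the geodesic curvature of the boundary does. Products with $(\R,-dt^2)$ give Lorentzian examples.
\end{example}

\begin{example}\label{ex:hole}
Let $M$ be the region $\{r\le r_0\}$ of the Kruskal spacetime, with $r_0>3m$, and let $p$ lie in the black hole; compare \cite{OS}. Then $M\setminus J^+(p)$ is analytic and globally hyperbolic, and has the same causal curves between boundary points as $M$. An isometry from it onto $M$ fixing the boundary would be the inclusion, by analyticity, and the inclusion is not onto. So $D(M_j)$ cannot be replaced by $M_j$ in Theorem \ref{thm:gh}.
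\end{example}

\begin{example}\label{ex:funnel}
Take two compact hyperbolic surfaces of different genus, each with one geodesic boundary circle of the same length $\ell$, and attach the same truncated funnel to each. The new boundaries are strictly convex. For small $\ell$, the collar lemma gives isometric collars of width greater than $\ell$ behind the two closed geodesics. A path from the funnel that crosses this collar and returns can be shortened by an arc of the closed geodesic. So the boundary distance functions agree, and the products with $(\R,-dt^2)$ have the same boundary time separation. Thus Theorem \ref{thm:bdry} fails if both (a) and (b) are dropped.
\end{example}

\end{document}
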